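\documentclass[11pt, oneside, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathcal E}
\newcommand{\n}{\mathbf n}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rea}{\operatorname{Re}}

\begin{document}
\begin{abstract}
Among the unit balls of real norms, the volume product is minimized by the cube (OpenAI, 2026). Among the unit balls of complex norms, the expected minimizer is the polydisc, and this is known for Reinhardt bodies (Saint-Raymond, 1981). We prove this complex form of Mahler's conjecture for all norms on $\C^2$. The volume product is at least $\pi^4/6$, and the only minimizers are the linear images of the bidisc and of its polar. The main step is a linear inequality between the volumes of a body in John position and of its polar, obtained by integrating over the faces of the convex set of all inscribed ellipsoids.
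\end{abstract}
\title{The complex Mahler conjecture in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $K\subset\C^n$ be a {\em complex convex body}, i.e., the closed unit ball of a complex norm, and let
\[
K^\circ=\{b\in\C^n:|b^*z|\le1\text{ for all }z\in K\}
\]
be its polar. Writing $|\cdot|$ for Lebesgue measure, one has the following bounds on the linearly invariant quantity $|K||K^\circ|$, the {\em volume product} of $K$:
\begin{itemize}
\item[$(a)$] $|K||K^\circ|\le(\pi^n/n!)^2$, which is the value for the Euclidean ball,
\item[$(b)$] $|K||K^\circ|\ge16^n/(2n)!$, which is the value for the cube in $\R^{2n}$, and
\item[$(c)$] if $K$ is Reinhardt, then
\begin{equation}\label{eq:conj}
|K||K^\circ|\ge\frac{(2\pi^2)^n}{(2n)!},
\end{equation}
which is the value for the polydisc.
\end{itemize}

Here $(a)$ is the Blaschke--Santal\'o inequality, and $(c)$ is due to Saint-Raymond \cite{SR81}. The bound $(b)$ is Mahler's conjecture for origin-symmetric bodies in $\R^{2n}$. That conjecture was proved in $\R^2$ by Mahler \cite{Ma39}, in $\R^3$ by Iriyeh and Shibata \cite{IS20}, and in all dimensions in the recent preprint \cite{OA26}. Earlier lower bounds of the right exponential order are in \cite{BM87,Ku08}; see \cite{FMZ23} for a survey.

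By \cite{OA26}, only polytopes attain the bound $(b)$, so it is never sharp for a complex body. We refer to the statement that \eqref{eq:conj} holds for all complex convex bodies as the {\em complex Mahler conjecture}. It is trivial for $n=1$. For $n=2$, it predicts the minimum $\pi^4/6\approx16.23$, whereas $(b)$, the best general bound that we have found in the literature, gives $32/3\approx10.67$. We settle this case.

\begin{theorem}\label{th:main}
Let $K\subset\C^2$ be a complex convex body. Then,
\[
|K||K^\circ|\ge\frac{\pi^4}{6}.
\]
Equality holds if and only if $K$ is a complex linear image of either $\{\max(|z_1|,|z_2|)\le1\}$ or $\{|z_1|+|z_2|\le1\}$.
\end{theorem}

In contrast with the real plane, the two minimizers are not linearly equivalent. Our argument does not reach the dimensions $n\ge3$, apart from the class of bodies in Remark~\ref{rk:sums}.

We say that $K$ is in {\em John position} if the Euclidean unit ball has the largest volume among the complex ellipsoids contained in $K$. The bidisc is in John position, and it minimizes a linear combination of the two volumes there.

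\begin{theorem}\label{th:john}
Let $K\subset\C^2$ be a complex convex body in John position, and let $\ell=59/80$. Then,
\[
|K|+6\ell\,|K^\circ|\ge(1+\ell)\pi^2.
\]
Equality holds for the bidisc.
\end{theorem}

We now describe the proofs. Let $a(K)$ be the value of $|K|/\pi^2$ after $K$ is put in John position. This number is at most $1$, and Theorem~\ref{th:john} implies the inequality of Theorem~\ref{th:main} whenever $a(K)\ge\ell$. Since $K$ and $K^\circ$ have the same volume product, it is enough to show that one of $a(K)$ and $a(K^\circ)$ exceeds $\ell$ when $|K||K^\circ|\le\pi^4/6$. This spares us any analysis near the second minimizer. It rests on two facts:
\begin{itemize}
\item[$1.$] a body with a small volume product is far from every ellipsoid, and
\item[$2.$] if $K$ is far from every ellipsoid, then $a(K)$ or $a(K^\circ)$ is large.
\end{itemize}
For $1$, we pull back the volume of $K^\circ$ by the duality map $\partial K\to\partial K^\circ$, and apply Stokes' theorem; see Lemma~\ref{le:sandwich}. The same change of variables is used by Lindholm \cite{Li02} and Chatterjee \cite[Lemma~2.2]{Ch25} to pass between a domain and its dual complement. For $2$, we use a complex version of Ader's condition for the ellipsoid realizing the Banach--Mazur distance \cite{Ad38,GK26}; see Lemma~\ref{le:ader}.

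For Theorem~\ref{th:john}, we may assume that the norm is the maximum of finitely many functions $|b_j^*z|$. The ellipsoids inside $K$ then correspond to the positive matrices in a polyhedron in the four-dimensional space of Hermitian matrices. We express $|K|$ through the areas of the two-dimensional faces of this set, and bound $|K^\circ|$ by data at its matrices of rank one. Weighted forms of Green's theorem carry these terms to the edges, and then to the vertices. The John ellipsoid is a vertex which contributes at least the required constant, and every other vertex contributes a non-negative amount. The level sets of the determinant cut this set in the inner parallel bodies of an intersection of horoballs in hyperbolic $3$-space. In this respect, the argument is related to the use of inner parallel bodies and the Gauss--Bonnet theorem in reverse isoperimetric problems by Drach, Tatarko and Solanes \cite{DT23,DST26}. Neither theorem uses $(a)$, $(b)$ or $(c)$.

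\section{Preliminaries}
This section fixes the notation, and treats the two positions of a body that we need.

\subsection{Notation} From now on, a {\em body} is a complex convex body in $\C^2$.
\begin{itemize}
\item[(1)] Vectors in $\C^2$ are columns, and $b^*$ is the conjugate transpose of $b$. The closed Euclidean unit ball is $\B$, so that $|\B|=\pi^2/2$.
\item[(2)] $S^2$ is the unit sphere of $\R^3$, and $\sigma$ is its normalized area measure.
\item[(3)] For $y\in\R^3$, we put
\[
\varrho(y)=\frac12\begin{pmatrix}1+y_3&y_1-iy_2\\y_1+iy_2&1-y_3\end{pmatrix}.
\]
Then $2\tr(\varrho(y)\varrho(y'))=1+y\cdot y'$ and $4\det\varrho(y)=1-|y|^2$. Each real affine function on $\R^3$ has the form $\tr(E\varrho(y))$ with $E$ Hermitian.
\item[(4)] The Hopf map $\n:\C^2\setminus\{0\}\to S^2$ is defined by $\varrho(\n(z))=zz^*/|z|^2$.
\item[(5)] $\E(K)$ is the set of Hermitian matrices $Q\ge0$ with $b^*Qb\le1$ for all $b\in K^\circ$. Equivalently, $K$ contains the ellipsoid $Q^{1/2}\B$, whose volume is $|\B|\det Q$.
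\item[(6)] $a(K)=|K|/(\pi^2\max_{\E(K)}\det)$. This is a linear invariant.
\item[(7)] $d_{BM}(K)$ is the least $R$ such that $\B\subset AK\subset R\B$ for some $A\in GL_2(\C)$. Note that $d_{BM}(K^\circ)=d_{BM}(K)$.
\item[(8)] If $\B\subset K$, the elements of $\partial K\cap\partial\B=K^\circ\cap\partial\B$ are called {\em contact points}.
\end{itemize}

The first lemma is John's criterion \cite{Jo48} in our setting.

\begin{lemma}\label{le:john}
A body $K\supset\B$ is in John position if and only if $0$ is a convex combination of the Hopf images of its contact points. In this case, $\det Q<1$ for all $Q\in\E(K)\setminus\{I\}$.
\end{lemma}
\begin{proof}
If $0=\sum\lambda_j\n(b_j)$ is such a combination, then $\sum\lambda_jb_jb_j^*=I/2$. Hence, $\tr Q\le2$ on $\E(K)$, which gives $\det Q\le1$, with equality only for $Q=I$. If there is no such combination, separation gives a Hermitian $E$ with $\tr E>0$, and $b^*Eb<0$ at all contact points. For small $\epsilon>0$, the matrix $I+\epsilon E$ lies in $\E(K)$ by compactness, and its determinant exceeds $1$.
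\end{proof}

Next comes the analogue in $\C^2$ of Ball's bound on the volume ratio \cite{Ba89}. We give a direct proof, which includes the equality case.

\begin{lemma}\label{le:vr}
Every body satisfies $a(K)\le1$, and equality holds only for linear images of the bidisc.
\end{lemma}
\begin{proof}
Let $K$ be in John position. Choose contact points $b_1,\dots,b_m$ whose Hopf images $n_j$ are distinct and contain $0$ in their convex hull. Then $\eta(p)=\max_jn_j\cdot p$ is non-negative on $S^2$. Each non-zero $z\in K$ satisfies $|z|^2(1+\eta(\n(z)))\le2$. In polar coordinates, this gives
\[
|K|\le2\pi^2\int_{S^2}\frac{d\sigma}{(1+\eta)^2}.
\]
On the cell $\{p:\eta(p)=n_j\cdot p\}$, we have $|\nabla\eta|^2=1-\eta^2$ and $\Delta\eta=-2\eta$, and therefore
\[
\operatorname{div}\left(\frac{\eta\,\nabla\eta}{2(1+\eta)^2}\right)=\frac1{(1+\eta)^2}-\frac12.
\]
Along the side shared with the $k$-th cell, the outward normal derivative of $\eta$ is $-|n_j-n_k|/2<0$. The divergence theorem on each cell now yields $|K|\le\pi^2$.

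In case of equality, $\eta$ vanishes on every side. A side is an arc of positive length, and it can be orthogonal to both $n_j$ and $n_k$ only if $n_k=-n_j$. Then $b_j,b_k$ are orthonormal. So $K$ lies in a unitary image of the bidisc, and has the same volume.
\end{proof}

\begin{lemma}\label{le:ader}
Suppose that $\B\subset K\subset R\B$, where $R=d_{BM}(K)$. Then $R^2\le2$, and
\[
a(K)\ge(R^2-1)\frac{|K|}{R^2|\B|}.
\]
\end{lemma}
\begin{proof}
The sets $C_1=\partial K\cap\partial\B$ and $C_2=\partial K\cap\partial(R\B)$ are compact and non-empty. Suppose that the convex hulls of $\n(C_1)$ and $\n(C_2)$ are disjoint. Then some Hermitian form $z^*Ez$ is positive on $C_1$ and negative on $C_2$. For small $\epsilon>0$, we get $1<z^*(I+\epsilon E)z<R^2$ on $\partial K$, contrary to the minimality of $R$. Thus, the two hulls share a point $y$, which is Ader's condition.

For $b\in C_1$ and $z\in C_2$, the inequality $|b^*z|\le1$ reads $\n(b)\cdot\n(z)\le2R^{-2}-1$. Averaging in both variables gives $|y|^2\le2R^{-2}-1$, and in particular $R^2\le2$. If $Q\in\E(K)$, then $\tr(\varrho(y)Q)\le1$, because $C_1\subset K^\circ$. By the AM--GM inequality,
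\[
2(1-R^{-2})\det Q\le(1-|y|^2)\det Q=4\det(\varrho(y)Q)\le1.
\]
The bound on $a(K)$ follows, as $\pi^2=2|\B|$.
\end{proof}

\section{The duality map}
Given a body $K$, define functions $s$ and $t$ on $S^2$ by $s(\n(z))=|z|^2$ for $z\in\partial K$, and $t(\n(b))=|b|^2$ for $b\in\partial K^\circ$. Then,
\begin{equation}\label{eq:st}
|K|=|\B|\int s^2\,d\sigma,\qquad|K^\circ|=|\B|\int t^2\,d\sigma,\qquad s(p)\,t(q)\,(1+p\cdot q)\le2\quad(p,q\in S^2).
\end{equation}
Assume for now that $K$ is smooth and strongly convex. The {\em duality map} sends $z\in\partial K$ to the unique $b\in\partial K^\circ$ with $b^*z=1$. It is a diffeomorphism that commutes with multiplication by $e^{i\theta}$. Hence, it induces a diffeomorphism $T$ of $S^2$, and the inequality in \eqref{eq:st} is an equality for $q=T(p)$. Below, $q=T(p)$, $s=s(p)$, $t=t(q)$ and $c=p\cdot q=\cos\theta$ are all viewed as functions of $p$, with $0\le\theta<\pi$. Thus,
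\begin{equation}\label{eq:stc}
st(1+c)=2.
\end{equation}
Choose a unit vector $e\perp p$ with $q=cp+\sin\theta\,e$, and put $e'=ce-\sin\theta\,p$ and $m=p\times e$. The choice is arbitrary when $q=p$. The pairs $(e,m)$ and $(e',m)$ are positively oriented orthonormal bases of the tangent planes at $p$ and $q$. Let $M=(M_{ij})$ be the matrix of the differential of $T$ in these bases.

\begin{lemma}\label{le:stokes}
The matrix $M$ is symmetric and positive semidefinite. Moreover,
\begin{align}
\int st(M_{11}+M_{22})\,d\sigma&=2,\label{eq:id1}\\
\int(3s^2t-s\det M)\,d\sigma&=\int(s^2tM_{11}+sM_{22})\,d\sigma,\label{eq:id2}\\
\int(3st^2\det M-t)\,d\sigma&=\int(tM_{11}+st^2M_{22})\,d\sigma.\label{eq:id3}
\end{align}
\end{lemma}
\begin{proof}
The function $\log s(p')+\log t(q')+\log(1+p'\cdot q')$ is maximal at $(p',q')=(p,q)$. Hence,
\begin{equation}\label{eq:grad}
\nabla\log s(p)=-\frac{\sin\theta}{1+c}\,e,\qquad(\nabla\log t)(q)=\frac{\sin\theta}{1+c}\,e'.
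\end{equation}
Its mixed second derivative at that point is the bilinear form
\[
(v,v')\mapsto\frac{v\cdot v'}{1+c}-\frac{(v\cdot q)(v'\cdot p)}{(1+c)^2},
\]
whose matrix in our bases is $I/(1+c)$. The gradient in $p'$ vanishes along the graph of $T$. Differentiating this relation shows that $-M/(1+c)$ is the Hessian in $p'$ at a maximum. This proves the first assertion.

Consider the smooth $1$-forms $\lambda_1=(p\times q)\cdot dp$ and $\lambda_2=(p\times q)\cdot dq$ on $S^2$. We have $p\times q=\sin\theta\,m$, and the derivatives of $p\times q$ in the directions $e$ and $m$ are
\[
c(M_{11}-1)m-M_{21}e\qquad\text{and}\qquad e'+cM_{12}m-M_{22}e.
\]
Identifying a $2$-form with its value on $(e,m)$, we obtain
\[
d\lambda_1=-2c+cM_{11}+M_{22},\qquad d\lambda_2=-M_{11}-cM_{22}+2c\det M.
\]
Together with \eqref{eq:grad}, this gives, for all integers $i,j$,
\begin{align*}
d(s^it^j\lambda_1)&=s^it^j\left[-2c-i(1-c)+(c+j(1-c))M_{11}+M_{22}\right],\\
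d(s^it^j\lambda_2)&=s^it^j\left[-M_{11}-(c+i(1-c))M_{22}+(2c+j(1-c))\det M\right].
\end{align*}
By \eqref{eq:stc}, it follows that
\begin{align*}
d(st\lambda_1)&=st(M_{11}+M_{22})-2,\\
d\left(s^2t(3\lambda_1+\lambda_2)\right)&=2\left(-3s^2t+s^2tM_{11}+sM_{22}+s\det M\right),\\
d\left(st^2(\lambda_1+3\lambda_2)\right)&=2\left(3st^2\det M-t-tM_{11}-st^2M_{22}\right).
\end{align*}
Each of these forms has integral zero over $S^2$.
\end{proof}

\begin{lemma}\label{le:sandwich}
Let $K$ be any body with $\B\subset K\subset R\B$, where $R^2\le2$, and put
\begin{equation}\label{eq:XY}
X=\frac{|K|}{R^2|\B|},\qquad Y=\frac{R^2|K^\circ|}{|\B|}.
\end{equation}
Then, for $2/3\le\kappa\le3/2$,
\[
X+\kappa Y\ge\frac{1+\kappa}3+\frac{4\sqrt\kappa}{3R}.
\]
\end{lemma}
\begin{proof}
Average the norm $\|\cdot\|$ of $K$ against a smooth approximate identity on $U(2)$, and then replace $\|z\|^2$ by $(1-\epsilon)\|z\|^2+\epsilon|z|^2$. Both steps preserve the inclusions. So we may assume that $K$ is smooth and strongly convex.

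Put $k=\kappa R^2$, and add $k$ times \eqref{eq:id3} to \eqref{eq:id2}. Using $M_{11},M_{22}\ge0$, the AM--GM inequality and \eqref{eq:id1}, we get
\begin{align*}
\int t(3s^2-k)\,d\sigma+\int s(3kt^2-1)\det M\,d\sigma
&=\int st\left[\Big(s+\frac ks\Big)M_{11}+\Big(\frac1t+kt\Big)M_{22}\right]d\sigma\\
&\ge4\sqrt k.
\end{align*}
Since $1\le s\le R^2$ and $R^{-2}\le t\le1$, the factors $3s^2-k$ and $3kt^2-1$ are non-negative. We may therefore replace the factors $t$ and $s$ in front of them by $1$ and $R^2$. As $\det M$ is the Jacobian of $T$, formula \eqref{eq:st} shows that the left-hand side is at most $R^2(3X-\kappa+3\kappa Y-1)$.
\end{proof}

\section{Polyhedral norms}\label{S:poly}
In this section, $K=\{z:|b_j^*z|\le1,\ 1\le j\le N\}$, where $N\ge4$, and
\[
\mu_{ij}=|\det(b_i,b_j)|^2.
\]
We call $K$ {\em generic} if the following conditions hold.
\begin{itemize}
\item[(G1)] $|b_j|=1$ for $j\le4$, $|b_j|<1$ for $j>4$, and $0$ is an interior point of the convex hull of $\n(b_1),\dots,\n(b_4)$.
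\item[(G2)] Any four of the matrices $b_jb_j^*$ are linearly independent. The Hermitian solution $Q$ of the four corresponding equations $b_j^*Qb_j=1$ is invertible, and satisfies no fifth such equation.
\item[(G3)] $\sqrt{\mu_{ij}}\ne\sqrt{\mu_{ik}}+\sqrt{\mu_{jk}}$ whenever $i,j,k$ are distinct.
\end{itemize}
A generic body is in John position by Lemma~\ref{le:john}, and it has $0<\mu_{ij}\le1$ for $i\ne j$.

\begin{lemma}\label{le:generic}
Every body in John position is a Hausdorff limit of generic bodies.
\end{lemma}
\begin{proof}
Let $K_0$ be in John position. By Lemma~\ref{le:john} and Carath\'eodory's theorem, there are contact points $b_1,\dots,b_4$, possibly repeated, and numbers $\lambda_j>0$ with $\sum\lambda_j\n(b_j)=0$. Move $b_1,b_2,b_3$ slightly on $\partial\B$ to make their Hopf images linearly independent. Then move $b_4$ slightly so that $\n(b_4)$ is a positive multiple of $-\sum_{j\le3}\lambda_j\n(b_j)$. Finally, add a fine net $b_5,\dots,b_N$ of interior points of $K_0^\circ$. The resulting body is close to $K_0$, and satisfies (G1).

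Condition (G1) is open on the connected analytic manifold $(\partial\B)^4\times(\C^2)^{N-4}$. Conditions (G2) and (G3) hold off the zero sets of finitely many polynomials, and none of these vanishes identically on this manifold. Indeed, unit vectors whose Hopf images are in general position give $Q=I$ and $2\sqrt{\mu_{ij}}=|\n(b_i)-\n(b_j)|$, so they satisfy everything except the condition on five equations. Among any five vectors, one has a freely variable length, which takes care of that condition. A further small perturbation thus gives a generic body.
\end{proof}

Let $K$ be generic. Then $\E(K)=\{Q\ge0:b_j^*Qb_j\le1\text{ for all }j\}$. For a set $J$ of indices, put
\[
\E_J=\{Q\in\E(K):b_j^*Qb_j=1\text{ for }j\in J\}.
\]
The non-empty sets $\E_J$ with $|J|=3$ and $|J|=4$ are called {\em edges} and {\em vertices}. We write $x=\det Q$, so that $0\le x\le1$ on $\E(K)$.

On the plane $\{b_i^*Qb_i=b_j^*Qb_j=1\}$, the complex number $w=b_i^*Qb_j$ is an affine coordinate, and
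\begin{equation}\label{eq:xw}
x=\frac{1-|w|^2}{\mu_{ij}}.
\end{equation}
This coordinate identifies $\E_{\{i,j\}}$ with a set $F_{ij}$, which is the intersection of the closed unit disc with finitely many half-planes. Let $|F_{ij}|$ be its area, and $\vartheta_{ij}$ the length of $F_{ij}\cap\{|w|=1\}$.

\begin{lemma}\label{le:edge}
Let $\E_J$ be an edge, with $J=\{i,j,k\}$.
\begin{itemize}
\item[(i)] There is a non-degenerate triangle $\Delta_J\subset\R^2$ with circumcenter $0$, whose vertices $v_i,v_j,v_k$ satisfy $|v_i-v_j|^2=4\mu_{ij}$, and likewise for the other two sides.
\item[(ii)] Let $\rho$ be the circumradius of $\Delta_J$. The line through $\E_J$ has an affine coordinate $h$, unique up to sign, such that $x=(1-h^2)/\rho^2$.
\item[(iii)] Let $\alpha$ be the angle of $\Delta_J$ at $v_k$. After a rotation of the $w$-plane of $F_{ij}$, the condition $b_k^*Qb_k\le1$ reads $\rea w\ge\cos\alpha$, and $w=\cos\alpha\pm ih\sin\alpha$ on $\E_J$.
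\item[(iv)] $\E_J$ is an interval $h_-\le h\le h_+$, where $-1\le h_-<h_+\le1$. Each endpoint is either a matrix of rank one or a vertex.
\end{itemize}
Moreover, each vertex is positive definite, and is an endpoint of exactly four edges.
\end{lemma}
\begin{proof}
Write $b_k=\beta b_i+\beta'b_j$. Then $|\beta|^2=\mu_{jk}/\mu_{ij}$ and $|\beta'|^2=\mu_{ik}/\mu_{ij}$, while
\[
b_k^*Qb_k=|\beta|^2+|\beta'|^2+2\rea(\bar\beta\beta'w).
\]
After a rotation, the $k$-th condition becomes
\[
\rea w\ge\frac{\mu_{ik}+\mu_{jk}-\mu_{ij}}{2\sqrt{\mu_{ik}\mu_{jk}}}.
\]
The right-hand side lies in $[-1,1]$ because $\E_J\ne\emptyset$, and it is not $\pm1$ by (G3). The law of cosines gives (i), and identifies this number with $\cos\alpha$. Since $\mu_{ij}=\rho^2\sin^2\alpha$, formula \eqref{eq:xw} gives (ii) and (iii). By (G2), the polyhedron $\{Q:b_j^*Qb_j\le1\text{ for all }j\}$ is simple, and its vertices are invertible. The remaining assertions follow from this.
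\end{proof}

For a probability vector $\lambda=(\lambda_j)_{j\in J}$, set
\[
u=4\det\Big(\sum\lambda_jb_jb_j^*\Big)=4\sum_{i<j}\lambda_i\lambda_j\mu_{ij}.
\]
The matrix here has trace at most $1$, so $0\le u\le1$. If $\E_J$ is an edge and $v=\sum\lambda_jv_j\in\Delta_J$, then
\begin{equation}\label{eq:uv}
u=\rho^2-|v|^2.
\end{equation}
If $Q\in\E_J$, then the vectors $Q^{1/2}b_j$, $j\in J$, have length one. Putting $y=\sum\lambda_j\n(Q^{1/2}b_j)$, we get $\varrho(y)=Q^{1/2}(\sum\lambda_jb_jb_j^*)Q^{1/2}$, and hence
\begin{equation}\label{eq:uy}
1-|y|^2=xu.
\end{equation}
The equality $xu=1$ forces $Q=I$ by Lemma~\ref{le:john}, and then $J=\{1,2,3,4\}$ by (G1). Thus,
\begin{equation}\label{eq:regular}
xu<1\quad\text{whenever }Q\in\E_J\text{ and }|J|\le3.
\end{equation}
Taking $\lambda=(\frac12,\frac12)$, we see in particular that $x\mu_{ij}<1$ on $F_{ij}$, i.e., $0\notin F_{ij}$.

\begin{lemma}\label{le:volumes}
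Let $r_J\in\{0,1,2\}$ be the number of endpoints of rank one of the edge $\E_J$. Then,
\[
\frac2\pi|K|=\sum_{i<j}\frac{2|F_{ij}|}{\mu_{ij}},\qquad\qquad\frac{12}\pi|K^\circ|\ge\sum_{i<j}\mu_{ij}\vartheta_{ij}+\frac32\sum_{\text{\rm edges}}r_J|\Delta_J|.
\]
\end{lemma}
\begin{proof}
Both statements are invariant under $SL_2(\C)$. Up to null sets, $K$ is the disjoint union of the sets $K_i=\{z\in K:|b_i^*z|=\max_j|b_j^*z|\}$. Fix $i$, and choose coordinates with $b_i^*z=z_1$. For $j\ne i$, write $b_j^*z=\beta_j(z_2-\zeta_jz_1)$, where $|\beta_j|^2=\mu_{ij}$. Then
\[
K_i=\{z_1(1,\zeta):|z_1|\le1,\ \zeta\in C\},\qquad C=\{\zeta\in\C:\mu_{ij}|\zeta-\zeta_j|^2\le1\text{ for all }j\ne i\},
\]
so that $|K_i|=\frac\pi2|C|$. A Hermitian matrix with $b_i^*Qb_i=1$ has the form
\[
Q=\begin{pmatrix}1&\bar\zeta\\\zeta&|\zeta|^2+x\end{pmatrix},\qquad\text{with}\quad b_j^*Qb_j=\mu_{ij}(|\zeta-\zeta_j|^2+x),\quad b_j^*Qb_i=\beta_j(\zeta-\zeta_j).
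\]
It lies in $\bigcup_j\E_{\{i,j\}}$ precisely when $\zeta\in C$ and $x=\min_j(\mu_{ij}^{-1}-|\zeta-\zeta_j|^2)$. Hence, $C$ is tiled by similar copies of the sets $F_{ij}$, of areas $|F_{ij}|/\mu_{ij}$. Summing over $i$ proves the first formula.

For the second, we use $24|K^\circ|=\int_{\C^2}e^{-\|b\|_*}\,db$, where $\|b\|_*=\max_{z\in K}|b^*z|$. Let $z\in\partial K$, and suppose that $J=\{j:|b_j^*z|=1\}$ has two or three elements, so that $zz^*\in\E_J$. Consider the vectors
\begin{equation}\label{eq:cone}
b=\sum_{j\in J}t_j(b_j^*z)\,b_j,\qquad t_j>0.
\end{equation}
They satisfy $\|b\|_*=b^*z=\sum t_j$. Any $z'\in K$ with $b^*z'=\sum t_j$ has $b_j^*z'=b_j^*z$ for all $j\in J$, and so equals $z$. Different points $z$ therefore give disjoint sets of vectors.

For $J=\{i,j\}$, the vectors \eqref{eq:cone} are the combinations $\tau b_i+\tau'b_j$ in which $\arg(\tau/\tau')$ lies in a set of measure $\vartheta_{ij}$, and $\|b\|_*=|\tau|+|\tau'|$. They contribute $2\pi\mu_{ij}\vartheta_{ij}$ to the integral.

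If $zz^*$ is an endpoint of an edge $\E_J$, choose coordinates with $z=(1,0)$. Then $(b_j^*z)b_j=(1,\gamma_j)$, where $|\gamma_i-\gamma_j|^2=\mu_{ij}$. The points $e^{i\theta}z$ give the vectors $b=\tau(1,\gamma)$, where $\tau\in\C\setminus\{0\}$, and $\gamma$ ranges over an open triangle of area $|\Delta_J|/4$. Here $\|b\|_*=|\tau|$, so the contribution is $\frac14|\Delta_J|\int_\C|\tau|^2e^{-|\tau|}\,d\tau=3\pi|\Delta_J|$. Adding the contributions completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}
We use Theorem~\ref{th:john}, which is proved independently in the next section. The bidisc has volume $\pi^2$, and its polar has volume $\pi^2/6$. So it suffices to show that if $|K||K^\circ|\le\pi^4/6$, then $K$ or $K^\circ$ is a linear image of the bidisc.

Put $K$ in a position where $\B\subset K\subset R\B$ with $R=d_{BM}(K)$. Then $R^2\le2$ by Lemma~\ref{le:ader}. With $X$ and $Y$ as in \eqref{eq:XY}, our assumption is that $XY\le2/3$. Replacing $K$ by $RK^\circ$ preserves the inclusions, and interchanges $X$ and $Y$. We may thus assume that $X\ge Y$. We claim that
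\begin{equation}\label{eq:claim}
(R^2-1)X>\ell=0.7375.
\end{equation}

First, suppose that $X\le\frac32Y$. Apply Lemma~\ref{le:sandwich} with $\kappa=X/Y$, and divide by $2\sqrt\kappa$. This gives
\[
\sqrt{XY}\ge\frac13+\frac2{3R}.
\]
As $XY\le2/3$, we must have $R\ge R_0=2/(\sqrt6-1)$. Since $X\ge\sqrt{XY}$, and $(R^2-1)(\frac13+\frac2{3R})$ increases with $R$,
\[
(R^2-1)X\ge(R_0^2-1)\sqrt{\frac23}=\frac{16+\sqrt6}{25}>0.7379.
\]

Next, suppose that $X>\frac32Y$. Then $Y<2/3$. Also, $Y\ge R^{-2}$, because $K^\circ\supset R^{-1}\B$. Lemma~\ref{le:sandwich} with $\kappa=3/2$ gives
\begin{equation}\label{eq:case2}
X+\frac32Y\ge\frac56+\frac{2\sqrt6}{3R}.
\end{equation}
If $R^2\le7/4$, the right-hand side exceeds $2.06$, and $4/7\le Y<2/3$. The function $Y(2.06-\frac32Y)$ increases on this interval, so $XY>\frac47(2.06-\frac67)>\frac23$, which is impossible. Therefore, $R^2>7/4$. By \eqref{eq:case2} and $R^2\le2$, we have $2X>\frac56+\frac2{\sqrt3}>1.98$. Hence, $(R^2-1)X>0.74$, and \eqref{eq:claim} holds in both cases.

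By \eqref{eq:claim} and Lemmas~\ref{le:vr} and~\ref{le:ader}, the number $a=a(K)$ satisfies $\ell<a\le1$. Now move $K$ to John position, so that $|K|=\pi^2a$. Theorem~\ref{th:john} gives
\[
1\ge\frac{6}{\pi^4}|K||K^\circ|\ge\frac{a(1+\ell-a)}{\ell}=1+\frac{(1-a)(a-\ell)}{\ell}.
\]
It follows that $a=1$. By Lemma~\ref{le:vr}, $K$ is a linear image of the bidisc. \qed

\section{Proof of Theorem~\ref{th:john}}
The proof uses two weight functions. We state their properties first, and construct them in Section~\ref{SS:weights}. Subscripts $x$ and $u$ denote partial derivatives.

\begin{lemma}\label{le:weights}
There are smooth functions $g(x,u)$ and $\omega(x,u)$ on $[0,1]^2\setminus\{(1,1)\}$ with the following properties, where
\[
G(x,\mu)=(1-x\mu)\int_0^1g\left(x,\mu(1-\tau^2)\right)d\tau.
\]
\begin{itemize}
\item[(i)] $G(0,\mu)=\ell\mu$, $G_x\le1$, and $\omega(0,u)=\frac32\ell$.
\item[(ii)] $g+u\omega-2(1-xu)\omega_x\ge0$.
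\item[(iii)] $\omega+xg-(1-xu)g_u\ge0$.
\item[(iv)] The function $f=(1-xu)^{3/2}\omega$ is non-increasing in $u$, and $f(1,u)\ge\frac12(1+\ell)$.
\end{itemize}
\end{lemma}

By Lemma~\ref{le:generic}, we may assume that $K$ is generic. We keep the notation of Section~\ref{S:poly}. By \eqref{eq:regular}, the weights are smooth wherever they are evaluated below.

\subsection{From the faces to the edges}
Fix a non-empty $F_{ij}$, and write $\mu=\mu_{ij}$ and $\varphi=\arg w$. By \eqref{eq:xw}, the exterior derivative of $G(x,\mu)\,d\varphi$ is $-2G_x/\mu$ times the area form. Since $0\notin F_{ij}$, Green's theorem and Lemma~\ref{le:weights}(i) give
\begin{equation}\label{eq:green}
\frac{2|F_{ij}|}{\mu}\ge-\int_{\partial F_{ij}}G(x,\mu)\,d\varphi.
\end{equation}
The boundary of $F_{ij}$ consists of arcs of the unit circle, and of the edges $\E_J$ with $J=\{i,j,k\}$. The arcs contribute $-\ell\mu\vartheta_{ij}$ to the right-hand side. In the coordinate of Lemma~\ref{le:edge}(iii), the set $F_{ij}$ lies to the right of $\E_J$, so this edge is traversed downwards. It contributes
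\begin{equation}\label{eq:side}
\int_{h_-}^{h_+}\frac{G(x,\mu)}{1-x\mu}\,\sin\alpha\cos\alpha\,dh.
\end{equation}

The side $[v_i,v_j]$ of $\Delta_J$ has length $2\rho\sin\alpha$, and $v\cdot\nu=\rho\cos\alpha$ on it, where $\nu$ is the outward normal. Along this side, $u=\mu(1-\tau^2)$ for an affine parameter $\tau\in[-1,1]$. So the integrand in \eqref{eq:side} is $1/(2\rho^2)$ times the flux through this side of the vector field $g(x,u)\,v$, where $u$ is given by \eqref{eq:uv}. This field has divergence $2(g-|v|^2g_u)$. Each edge $\E_J$ lies in three faces, one for each side of $\Delta_J$. Summing \eqref{eq:green}, and using Lemma~\ref{le:volumes}, we obtain
\begin{equation}\label{eq:step1}
\frac2\pi|K|+\ell\sum_{i<j}\mu_{ij}\vartheta_{ij}\ge\sum_{\text{edges}}\int_{h_-}^{h_+}\frac1{\rho^2}\int_{\Delta_J}\left(g-|v|^2g_u\right)dv\,dh.
\end{equation}

\subsection{From the edges to the vertices}
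On an edge $\E_J$, define
\[
\Phi_J(h)=h\int_{\Delta_J}\omega(x,u)\,dv,\qquad\text{so that}\qquad\Phi_J'(h)=\frac1{\rho^2}\int_{\Delta_J}\left(\rho^2\omega-2h^2\omega_x\right)dv.
\]
From $h^2=1-\rho^2x$ and \eqref{eq:uv}, we have $h^2+x|v|^2=1-xu$ and $h^2u+|v|^2=\rho^2(1-xu)$. Therefore,
\begin{multline*}
(1-xu)\left(g-|v|^2g_u+\rho^2\omega-2h^2\omega_x\right)\\
=h^2\left(g+u\omega-2(1-xu)\omega_x\right)+|v|^2\left(\omega+xg-(1-xu)g_u\right).
\end{multline*}
This is non-negative by (ii) and (iii) of Lemma~\ref{le:weights}. So the term of $\E_J$ in \eqref{eq:step1} is at least $\Phi_J(h_-)-\Phi_J(h_+)$.

As $\Phi_J$ is odd, each endpoint contributes $\Phi_J(h)$, provided that the sign of $h$ is chosen so that $h$ increases as one enters the edge from that endpoint. We adopt this convention. At an endpoint of rank one, $h=-1$ and $x=0$, so the contribution is $-\frac32\ell|\Delta_J|$. Moving these terms to the left, and using the second part of Lemma~\ref{le:volumes}, we get
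\begin{equation}\label{eq:step2}
\frac2\pi\left(|K|+6\ell|K^\circ|\right)\ge\sum_{\text{vertices }Q}\Phi(Q),
\end{equation}
where $\Phi(Q)$ is the sum of the contributions of the four edges at $Q$.

\subsection{The contribution of a vertex}
Let $Q$ be a vertex. Let $\Sigma\subset\R^3$ be the tetrahedron spanned by the four points $n_j=\n(Q^{1/2}b_j)$ with $b_j^*Qb_j=1$. It is non-degenerate by (G2). Let $l$ be one of the four indices, and let $J$ consist of the other three. By \eqref{eq:uy}, $|n_i-n_j|^2=4x\mu_{ij}$. Hence, the face of $\Sigma$ opposite to $n_l$ is congruent to $\sqrt x\,\Delta_J$, and its plane is at distance $\sqrt{1-\rho^2x}=|h|$ from the origin.

To find the sign of $h$, let $\lambda_j$ be the barycentric coordinates of the origin with respect to $\Sigma$. Then $\sum\lambda_jb_jb_j^*=\frac12Q^{-1}$. The direction $E$ in which $\E_J$ leaves $Q$ satisfies $b_j^*Eb_j=0$ for $j\in J$, and $b_l^*Eb_l<0$. The derivative of $\log\det$ in this direction is $\tr(Q^{-1}E)=2\lambda_l\,b_l^*Eb_l$. It also has the sign of $-h$. Thus, $h$ has the sign of $\lambda_l$, which means that $h=y\cdot\nu$ on this face, where $\nu$ is the outward normal of $\Sigma$. Using \eqref{eq:uy} once more, we conclude that
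\[
\Phi(Q)=\frac1x\int_{\partial\Sigma}\omega\Big(x,\frac{1-|y|^2}x\Big)\,y\cdot\nu\,dA=\frac1x\int_{\partial\Sigma}f\Big(x,\frac{1-|y|^2}x\Big)\frac{y\cdot\nu}{|y|^3}\,dA.
\]

If $Q\ne I$, then $|y|^2\ge1-x>0$ on $\Sigma$. The field $y/|y|^3$ is divergence-free there, and its coefficient is a non-decreasing function of $|y|$ by Lemma~\ref{le:weights}(iv). The divergence theorem gives $\Phi(Q)\ge0$.

The matrix $I$ is a vertex, and its tetrahedron contains the origin in its interior by (G1). So $|y|^{-3}\,y\cdot\nu\,dA$ is a positive measure of mass $4\pi$, and Lemma~\ref{le:weights}(iv) gives $\Phi(I)\ge2\pi(1+\ell)$. Now \eqref{eq:step2} is the inequality of Theorem~\ref{th:john}. It remains to prove the lemma.

\subsection{Construction of the weights}\label{SS:weights}
Let $c_1,\dots,c_{11}$ be the numbers in Table~\ref{tab}, and let $c_n=0$ for $n\ge12$. With empty sums equal to zero, put
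\[
H_n=\sum_{j=1}^n\frac1j,\qquad D_n=\sum_{j=1}^nc_j,\qquad\Xi_n=\sum_{j=1}^n\frac{c_j}{j+1},
\]
\[
\chi_n=\frac1{n+1}\Big(\frac1{3n}+c_n\Big),\qquad S_n=\sum_{j=1}^n\chi_j=\frac n{3(n+1)}+\Xi_n.
\]
Note that $0\le D_n\le0.343$. For $n\ge0$, define
\begin{align*}
U_n&=\frac\ell2\Big(1+\frac{2+H_n}{2n+1}\Big),\\
V_n&=\frac1{2(n+1)}\sum_{j=0}^{n-1}S_j=\frac{S_n}2-\frac{D_n+H_n/3}{2(n+1)},\\
W_n&=\frac{2n+3}{6(n+2)}-Z_n,\qquad\text{where}\quad Z_n=\frac1{2(n+2)}\sum_{j=0}^n\Xi_j=\frac{\Xi_n}2-\frac{D_n}{2(n+2)}.
\end{align*}
The second expressions for $V_n$ and $Z_n$ come from changing the order of summation. Set
\[
\gamma_0=x,\qquad\gamma_n=\frac\ell x+S_{n-1}+x(1-S_n)\quad(n\ge1),\qquad\omega_n=U_n+xV_n+x^2W_n\quad(n\ge0).
\]
Let $k_n$ be given by $(1-\xi)^{-3/2}=\sum k_n\xi^n$. Then $2nk_n=(2n+1)k_{n-1}$, and $\int_0^1(1-\tau^2)^nd\tau=1/k_n$. Our weights are
\[
g=\sum_{n=0}^\infty k_n\gamma_n\,(xu)^n,\qquad\omega=\sum_{n=0}^\infty k_n\omega_n\,(xu)^n.
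\]
Every term is a polynomial in $x$ and $u$, and the sequences $S_n,U_n,V_n,W_n$ are bounded. So both sums are analytic on $\{|xu|<1\}$. We check the inequalities of the lemma term by term.

\begin{table}[ht]
\small
\setlength{\tabcolsep}{4.5pt}
\begin{tabular}{c|ccccccccccc}
$n$&1&2&3&4&5&6&7&8&9&10&11\\\hline
$1000\,c_n$&0&58&60&54&47&39&31&24&17&10&3\\
$1000\,D_n$&0&58&118&172&219&258&289&313&330&340&343\\
$1000\,L_n$&$-47.92$&8.13&14.43&14.53&13.50&12.34&11.27&10.34&9.53&8.84&8.24\\
$1000\,E_n$&$-48.33$&7.92&14.35&13.78&13.39&12.24&10.34&9.59&8.95&8.41&4.10
\end{tabular}
\medskip
\caption{The values of $c_n$ and $D_n$ are exact. The last two rows are the rational numbers in \eqref{eq:LE}, rounded to two decimals.}\label{tab}
\end{table}

\begin{proof}[Proof of Lemma~\ref{le:weights}]
(i) Integrating term by term,
\[
G(x,\mu)=(1-x\mu)\sum_{n\ge0}\gamma_n(x\mu)^n=x+\ell\mu-(1-\mu)\sum_{n\ge1}\chi_n\mu^nx^{n+1}.
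\]
Since $\chi_n\ge0$ and $\mu\le1$, we have $G_x\le1$. Also, $G(0,\mu)=\ell\mu$ and $\omega(0,u)=U_0=\frac32\ell$.

\medskip
(ii) In $g+u\omega-2(1-xu)\omega_x$, the coefficient of $k_n(xu)^n$ is $\gamma_0-2\omega_0'=0$ for $n=0$. For $n\ge1$, it is
\[
\gamma_n-2\omega_n'-\frac{2n}x\omega_n+\frac{2n}{2n+1}\Big(2\omega_{n-1}'+\frac{2n-1}x\omega_{n-1}\Big).
\]
By the definitions, the coefficients of $x^{-1}$, $1$ and $x$ in this expression are
\begin{align*}
\ell-2nU_n+\frac{2n(2n-1)}{2n+1}U_{n-1}&=0,\\
S_{n-1}-2(n+1)V_n+2nV_{n-1}&=0,\\
1-S_n-2(n+2)W_n+\frac{2n(2n+3)}{2n+1}W_{n-1}&=\frac{2Z_{n-1}}{2n+1}\ge0.
\end{align*}

\medskip
(iii) In $\omega+xg-(1-xu)g_u$, the coefficient of $k_n(xu)^n$ is
\[
\omega_n+x\left((n+1)\gamma_n-(n+\tfrac32)\gamma_{n+1}\right).
\]
It vanishes for $n=0$, because $W_0=\frac14$ and $S_1=\frac16$. For $n\ge1$, it equals $A_n-xB_n+x^2C_n$, where
\[
A_n=\frac{\ell(2+H_n)}{2(2n+1)},\qquad B_n=\frac1{3n}+c_n+\frac{D_n+H_n/3}{2(n+1)},\qquad C_n=\frac{D_n+(2n+3)c_{n+1}}{2(n+2)}.
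\]
From Table~\ref{tab}, $3D_n\le H_n$ and $2c_{n+1}\le c_n+\frac1{3n}$ for all $n\ge1$. Hence,
\[
2C_n\le\frac{D_n}{n+1}+2c_{n+1}\le B_n,
\]
and the quadratic is non-increasing on $0\le x\le1$. Its value at $x=1$ is $L_n-E_n$, where
\begin{equation}\label{eq:LE}
L_n=\frac{\ell(2+H_n)}{2(2n+1)}-\frac1{3n}-\frac{H_n}{6(n+1)},\qquad E_n=c_n-\frac{2n+3}{2n+4}c_{n+1}+\frac{D_n}{2(n+1)(n+2)}.
\end{equation}
Table~\ref{tab} shows that $L_n>E_n$ for $n\le11$. For $n\ge12$, we have $\frac\ell{2n+1}\ge\frac1{3n}$ and $H_n\ge3$, so
\[
L_n\ge\frac{3}{n+1}\Big(\frac\ell4-\frac16\Big)>\frac{0.05}{n+1}>\frac{0.343}{2(n+1)(n+2)}=E_n.
\]

\medskip
(iv) Differentiating the series,
\[
f_u=x\sqrt{1-xu}\,\sum_{n\ge0}(n+\tfrac32)k_n(\omega_{n+1}-\omega_n)(xu)^n.
\]
The increments of the three sequences are
\begin{align*}
U_{n+1}-U_n&=-\frac{\ell\big(1+H_n+\frac1{2n+2}\big)}{(2n+1)(2n+3)}\le-\frac{\ell(1+H_n)}{4(n+1)^2},\\
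V_{n+1}-V_n&=\frac{D_n+H_n/3}{2(n+1)(n+2)},\\
W_{n+1}-W_n&=\frac{1/3-D_{n+1}}{2(n+2)(n+3)}\le\frac{0.343-D_n}{2(n+1)(n+2)}.
\end{align*}
The rightmost members of the last two lines are non-negative. For $0\le x\le1$, we therefore get
\[
\omega_{n+1}-\omega_n\le\Big(\frac{0.343}2-\frac\ell4\Big)\frac{1+H_n}{(n+1)^2}<0.
\]
Thus, $f_u\le0$. Finally, $S_n-\Xi_n\to\frac13$, so at $x=1$ the sequence $\omega_n$ decreases to $\frac\ell2+\frac16+\frac13=\frac12(1+\ell)$. It follows that $\omega(1,u)\ge\frac12(1+\ell)(1-u)^{-3/2}$. This proves the lemma, and with it Theorem~\ref{th:john}.
\end{proof}

\section{Further remarks}
We end with a consequence in higher dimensions, and with two questions that our proof leaves open.

\begin{remark}\label{rk:sums}
Saint-Raymond \cite{SR81} proved the following product inequality. Let $K_j\subset\R^{m_j}$, $1\le j\le r$, be the unit balls of norms $\|\cdot\|_j$, and let $F$ be a $1$-unconditional norm on $\R^r$. Then the unit ball $K$ of the norm $F(\|z_1\|_1,\dots,\|z_r\|_r)$ satisfies
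\[
(m_1+\dots+m_r)!\,|K||K^\circ|\ge\prod_{j=1}^rm_j!\,|K_j||K_j^\circ|.
\]
By Theorem~\ref{th:main}, inequality \eqref{eq:conj} therefore holds in every dimension for all such sums of complex normed spaces of dimension at most two. The Reinhardt bodies are those for which all the summands are one-dimensional.
\end{remark}

\begin{remark}
We do not claim that the value $\ell=59/80$ is optimal. It was chosen to lie just below the number $(16+\sqrt6)/25$ in the proof of Theorem~\ref{th:main}. Since $|K|\le\pi^2$ in John position, Theorem~\ref{th:john} becomes stronger as $\ell$ decreases. The body $\{|z_1|+|z_2|\le\sqrt2\}$ is in John position, with $|K|=2\pi^2/3$ and $|K^\circ|=\pi^2/4$, so the inequality fails for $\ell<2/3$.

\smallskip
\noindent\textbf{Question.} Does $|K|+4|K^\circ|\ge5\pi^2/3$ hold for every body $K\subset\C^2$ in John position?
\end{remark}

\begin{remark}
Dimension two enters through the fact that every non-zero singular matrix in $\E(K)$ has rank one, and so comes from a point of $K$. This is what makes the boundary terms in \eqref{eq:step1} and \eqref{eq:step2} comparable with $|K^\circ|$. For $n\ge3$, matrices of intermediate rank appear, and we do not know how to treat them.

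\smallskip
\noindent\textbf{Question.} Does \eqref{eq:conj} hold for all complex convex bodies in $\C^n$ when $n\ge3$?
\end{remark}

\begin{thebibliography}{99}
\bibitem{Ad38} O.~B. Ader, \emph{An affine invariant of convex regions}, Duke Math. J. \textbf{4} (1938), 291--299.
\bibitem{Ba89} K. Ball, \emph{Volumes of sections of cubes and related problems}, in: Geometric Aspects of Functional Analysis, Lecture Notes in Math. \textbf{1376}, Springer, 1989, 251--260.
\bibitem{BM87} J. Bourgain and V.~D. Milman, \emph{New volume ratio properties for convex symmetric bodies in $\R^n$}, Invent. Math. \textbf{88} (1987), 319--340.
\bibitem{Ch25} A. Chatterjee, \emph{Dual realizations of Bergman spaces on strongly convex domains}, arXiv preprint, 2025.
\bibitem{DST26} K. Drach, G. Solanes and K. Tatarko, \emph{A reverse isoperimetric inequality in three-dimensional space forms}, arXiv:2603.08132.
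\bibitem{DT23} K. Drach and K. Tatarko, \emph{Reverse isoperimetric problems under curvature constraints}, arXiv:2303.02294.
\bibitem{FMZ23} M. Fradelizi, M. Meyer and A. Zvavitch, \emph{Volume product}, arXiv:2301.06131.
\bibitem{GK26} F. Grundbacher and T. Kobos, \emph{On certain extremal Banach--Mazur distances and Ader's characterization of distance ellipsoids}, Mathematika \textbf{72} (2026), e70062.
\bibitem{IS20} H. Iriyeh and M. Shibata, \emph{Symmetric Mahler's conjecture for the volume product in the $3$-dimensional case}, Duke Math. J. \textbf{169} (2020), 1077--1134.
\bibitem{Jo48} F. John, \emph{Extremum problems with inequalities as subsidiary conditions}, in: Studies and Essays Presented to R. Courant on his 60th Birthday, Interscience, 1948, 187--204.
\bibitem{Ku08} G. Kuperberg, \emph{From the Mahler conjecture to Gauss linking integrals}, Geom. Funct. Anal. \textbf{18} (2008), 870--892.
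\bibitem{Li02} N. Lindholm, \emph{A Paley--Wiener theorem for convex sets in $\C^n$}, Bull. Sci. Math. \textbf{126} (2002), 289--314.
\bibitem{Ma39} K. Mahler, \emph{Ein Minimalproblem f\"ur konvexe Polygone}, Mathematica (Zutphen) B \textbf{7} (1939), 118--127.
\bibitem{OA26} OpenAI, \emph{The symmetric Mahler conjecture and its equality cases}, preprint, September 2026, \url{https://github.com/openai/math}.
\bibitem{SR81} J. Saint-Raymond, \emph{Sur le volume des corps convexes sym\'etriques}, S\'eminaire d'Initiation \`a l'Analyse 1980/81, Exp. 11, Univ. Paris VI, 1981.
\end{thebibliography}
\end{document}
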